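# Nested Closed Paths at Negative and Complex Fugacity in Two-Dimensional Percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** For critical site percolation on the triangular lattice, we determine the large-size behavior of the nested-path one-point function $W_k(L)=\langle\mathcal R\,k^\ell\rangle$ in the complex plane of the fugacity $k$. Write $k=1+2\cos\pi\phi$ with $|\mathrm{Re}\,\phi|\le1$, and $X=\frac34\phi^2-\frac1{12}$. We prove that $|W_k(L)|\le L^{-\mathrm{Re}X+o(1)}$ for every $k$. Off the half-line $k\le-1$, and apart from at most a discrete set, $W_k(\lambda L)/W_k(L)\to\lambda^{-X}$. For almost every $k<-1$, $W_k$ oscillates in $\ln L$. The zeros of $W_k$ condense on the half-line with an explicit density. Previous proofs required nonnegative weights.

## Introduction

Many exponents of two-dimensional percolation were found by Coulomb-gas (CG) arguments and later proven for site percolation on the triangular lattice (STr) [4–6]. These proofs concern averages of positive quantities. The CG also makes predictions for averages with signs or phases, where the exponent is decided by cancellations.

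We view the sites of STr as hexagons at unit spacing, each black (occupied) or white (empty) with probability $\frac12$. A *circuit* is a closed path of one color, and a *loop* is a cluster boundary. The nested-loop operator gives a weight to each loop around a point, and its exponent was predicted in [3].

Song *et al.* [1] introduced the nested-path operator. In a hexagonal domain of diagonal $L$ with a neutral central site, its one-point function is $W_k(L)=\langle\mathcal R\,k^\ell\rangle$. Here $\mathcal R$ indicates a black path from the center to the boundary, and $\ell$ is the maximal number of disjoint black circuits around the center. They proved $W_2=1$, measured the exponent down to $k=-1$, and conjectured a formula for it. Song, Jacobsen, Nienhuis, Sportiello and Deng [2] then related nested paths to nested loops. Using the CG, they replaced the conjecture, for $k\ge-1$, by

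$$X(k)=\tfrac34\phi^2-\tfrac1{12},\qquad k=1+2\cos\pi\phi. \tag{1}$$

On the rigorous side, $k=0$ and $k=1$ give the two-arm and one-arm exponents [5,6]. Yao [8] obtained limit theorems for the number of circuits from the conformal-radius law of [7]. Ang, Sun, Yu and Zhuang [9] proved (1) for all $k>0$ in the conformal loop ensemble $\mathrm{CLE}_6$, with an extension to $4<\kappa<8$. Exact continuum annulus formulas are proven in [10].

To our knowledge, no proof reaches negative $k$ on the lattice. The term $\ell=0$ of $W_k$ is already of order $L^{-1/4}$, whereas (1) makes the full sum as small as $L^{-2/3}$. Knowing each term up to a factor $1+o(1)$ is therefore not enough.

## Results, summary

We prove (1) on STr for complex $k$, with at most isolated exceptions off the half-line $k\le-1$. We also describe the behavior on that half-line and locate the zeros of the polynomial $W_k(L)$. The formula itself is due to [2]. Our contribution is the control of the cancellations on the lattice.

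## Results, details

Define $X(k)$ by (1) with $|\mathrm{Re}\,\phi|\le1$. It is holomorphic in $\Omega=\mathbb C\setminus(-\infty,-1]$, and $\mathrm{Re}X$ is continuous on $\mathbb C$. On the half-line,

$$k=1-2\cosh\pi y,\qquad X=\tfrac23-\tfrac34y^2\pm\tfrac32iy,\qquad y\ge0. \tag{2}$$

**Theorem.** *Let $L\to\infty$ and $L'/L\to\lambda\in(0,\infty)$.*

*(a) $|W_k(L)|\le L^{-\mathrm{Re}X(k)+o(1)}$, locally uniformly in $k\in\mathbb C$.*

*(b) There is a set $Z\subset\Omega\setminus[0,\infty)$, with no accumulation point in $\Omega$, such that, locally uniformly in $\Omega\setminus Z$,*

$$\frac{W_k(L')}{W_k(L)}\to\lambda^{-X(k)},\qquad |W_k(L)|=L^{-\mathrm{Re}X(k)+o(1)}. \tag{3}$$

*This also holds in arbitrary simply connected lattice domains, with $L$ the conformal radius seen from the center.*

*(c) For every $k<-1$ outside a set of zero logarithmic capacity, there are complex numbers $C_L\ne0$ with*

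$$W_k(L)=\mathrm{Re}\,C_L+o(|C_L|),\qquad C_{L'}/C_L\to\lambda^{-X(k)}.$$

*(d) The number of zeros of $W_k(L)$ in any compact subset of $\Omega$ stays bounded. The counting measure of the zeros, divided by $\ln L$, converges vaguely to the measure on the half-line that gives mass $3y/2\pi$ to $[1-2\cosh\pi y,\,-1]$.*

## Method

We divide the lattice expectation by its own unknown size, extract a continuum limit, and classify all possible limits. This blow-up strategy is borrowed from elliptic regularity theory [11]. It needs no rate of convergence, because every error is measured relative to the quantity that has already undergone the cancellations.

Put $n=k-1$ and $K=\max(1,|n|)$. Then

$$\mathrm{Re}X(k)\le\tfrac23,\qquad \mathrm{Re}X(k)-X(K+1)\le\tfrac34. \tag{4}$$

The first bound is immediate, and for $K\le2$ so is the second. For $K>2$, use $|\mathrm{Re}\,\phi|\le1$ and $K\le2\cosh(\pi\,\mathrm{Im}\,\phi)$.

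*States.* A state $s$ is a simply connected finite union $D$ of hexagons containing the central one, with a boundary condition. The boundary is black on the counterclockwise arc from $a$ to $b$ and white elsewhere. The vertices $a,b$ each belong to just one hexagon of $D$, and either arc may be empty.

We close the interface from $a$ to $b$ into a loop by running outside the black arc. If the whole boundary is black, we add a loop just outside $D$. The *depth* of a hexagon is the number of loops around it. Let $N$ count the loops that surround the central hexagon without touching it, and set

$$u(s)=\langle n^N\rangle.$$

We write $s=(f,\theta)$, where $f$ maps the unit disc $\mathbb D$ conformally onto $D$, with $f(0)=0$, $f(1)=a$ and $f(e^{i\theta})=b$. White and black boundaries correspond to $\theta=0$ and $\theta=2\pi$. The conformal radius is $r=|f'(0)|$.

*Radial SLE.* For radial $\mathrm{SLE}_6$, let $F_t$ map $\mathbb D$ onto the unexplored component, fixing $0$ and sending $1$ to the tip. Then $F_t'(0)=e^{-t+iU_t}$, where $U$ is Brownian motion of variance $6t$. The angle of a second boundary point obeys

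$$d\theta_t=\cot(\theta_t/2)\,dt-dU_t,\qquad\text{with generator}\quad\mathcal L=3\partial_\theta^2+\cot(\theta/2)\,\partial_\theta .$$

As in [7], we reflect $\theta_t$ at $0$ and restart it from $0$ whenever it reaches $2\pi$. Let $N_t$ count the restarts.

For $X=\frac34\phi^2-\frac1{12}$, the solution of $\mathcal Lg=-Xg$ with $g=1+O(\theta^2)$ is

$$g_X(\theta)={}_2F_1\!\left(\tfrac13+\phi,\tfrac13-\phi;\tfrac56;\sin^2\tfrac\theta4\right),\qquad g_X(2\pi)=2\cos\pi\phi. \tag{5}$$

The roots of $g_X(2\pi)=n$ are $\frac34(\phi+2j)^2-\frac1{12}$, $j\in\mathbb Z$. For $k\in\Omega$, the root $X(k)$ is simple and all others have larger real part. For $k<-1$, the two simple roots (2) share the smallest real part.

*Inputs.* Besides the Russo–Seymour–Welsh (RSW) and van den Berg–Kesten (BK) inequalities, we use the following known results.

* **(I1)** The polychromatic two-arm and four-arm exponents are $\frac14$ and $\frac54$ [5].
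* **(I2)** When marked lattice domains converge in the Carathéodory sense, the interface, mapped to $\mathbb D$, converges to chordal $\mathrm{SLE}_6$ together with its driving function [4,13]. Until it separates $0$ from its target, this is a time-changed radial $\mathrm{SLE}_6$ [14].
* **(I3)** For $|\zeta|=1$, $x<x'\le\frac12$ and $j\le3$, the probability that $j$ disjoint monochromatic paths cross $f(\{x<|z-\zeta|<x'\})$ is at most $C(x/x')^{j(j+1)/6}+o(1)$. The error tends to $0$ as $r\to\infty$ at fixed $x,x'$, uniformly in $f$ and $\zeta$.
* **(I4)** The loops of a disc with white boundary converge to $\mathrm{CLE}_6$ [15]. If $\theta_0=0$, then at the $j$th restart $F_t(\mathbb D)$ is the component of $0$ inside the $j$th $\mathrm{CLE}_6$ loop around $0$ [7].

For straight half-annuli, (I3) is the half-plane arm bound [5,12]. It passes to conformal images by (I2), since crossings of a quadrilateral are read off from one interface [5]. Uniformity follows from the compactness of normalized univalent maps.

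## Proof of the identity $W_k=u$ for a white boundary

This is the color-inversion argument of [1,2]. Take the innermost circuit of either color around the center, then the innermost one outside it, and so on, $M$ in all. Inverting a circuit together with the sites between it and its predecessor shows that, given $M$, the colors are independent and uniform.

Every circuit around the center meets one of these. So $\mathcal R=1$ exactly when all $M$ are black, and then $\ell=M$. Also, $N$ is the number of color changes in the list of the $M$ colors followed by white. Hence

$$W_k=\langle(k/2)^M\rangle=\langle((1+n)/2)^M\rangle=u.\qquad\square$$

## Proof that blow-up limits exist

Fix a real $A\le0.68$ and put

$$m(t)=\sup\{r(s)^A|u(s)|:\ r(s)\le e^t\},\qquad t\ge0.$$

This is positive, since $u=1$ for a single hexagon with white boundary. It is finite and continuous in $k$, since $N\le Cr$.

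Let $I$ be the closed arc of $\partial\mathbb D$ from $1$ to $e^{i\theta}$, and $I'$ the complementary closed arc. Call a state $\tilde s$ *$\varepsilon$-inside* $s=(f,\theta)$ if:

* its domain lies between $f((1-\varepsilon)\mathbb D)$ and $D$;
* in the coordinate $f^{-1}$, its black and white arcs lie within $\varepsilon$ of $I$ and $I'$ respectively.

**Lemma 1.** *Uniformly for bounded $k$:*

*(i) $m(t+1)\le Cm(t)$ for large $t$.*

*(ii) If $\tilde s$ is $\varepsilon$-inside $s$, then, as $r=r(s)\to\infty$,*

$$|u(s)-u(\tilde s)|\le(\delta(\varepsilon)+o(1))\,m(\ln r)\,r^{-A},$$

*where $\delta(\varepsilon)\to0$ as $\varepsilon\to0$. For $\theta\le3\pi/2$ one may take $\delta=C\varepsilon^{0.95}$.*

The proof is in the supplementary material.

Let $t_j\to\infty$ and $k_j\to k$. Whenever $(e^{t_j}f,\theta)$ is a state, define, at fugacity $k_j$,

$$v_j(f,\theta)=e^{At_j}\,u(e^{t_j}f,\theta)/m(t_j).$$

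These pairs become dense among all $(f,\theta)$ with $f$ univalent, $f(0)=0$ and $0\le\theta\le2\pi$, for locally uniform convergence of $f$. If two sequences of them tend to the same $(f,\theta)$, a lattice approximation of $(f((1-\varepsilon)\,\cdot),\theta)$ is eventually $2\varepsilon$-inside both.

Lemma 1 thus makes the $v_j$ locally bounded and asymptotically equicontinuous. A subsequence converges locally uniformly to a continuous function $v$, which we call a *blow-up limit*. It has four properties.

* **(P1)** $|v|\le w(r):=C(r^{-A}+r^{A'})$ for some $A'>|A|$.
* **(P2)** $v(f,2\pi)=n\,v(f,0)$.
* **(P3)** Let $\theta\le\pi$ and $|\theta'-\theta|\le\varepsilon$. Let $\psi$ be a univalent self-map of $\mathbb D$ with $\psi(0)=0$ and $|\psi(z)-z|\le\varepsilon$. Then $|v(f\circ\psi,\theta')-v(f,\theta)|\le C\varepsilon^{0.95}w(r)$.
* **(P4)** $v(f\circ F_t,\theta_t)$ is a martingale until $\theta_t$ hits $0$ or $2\pi$. The same holds for the curve grown from the other marked point.

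Property (P1) follows from Lemma 1(i), and (P2) from color symmetry. For (P3), a lattice approximation of $(f\circ\psi((1-\varepsilon)\,\cdot),\theta)$ is $C\varepsilon$-inside approximations of both pairs, so Lemma 1(ii) applies.

For (P4), reveal the lattice interface from $a$ or from $b$. Until it separates the center from its target, the component of the center is a state with the same $N$. So $u$ is a martingale. Stop at a bounded conformal time, or when the angle leaves a compact subinterval of $(0,2\pi)$, and pass to the limit by (I2). Continuity of $v$ removes the restriction on the angle. $\square$

## Proof of the classification of blow-up limits

For a given $t$, let $\tau$ be the first time at or after $t$ at which the angle is at most $\pi$. The next lemma is also proven in the supplementary material.

**Lemma 2.** *For every starting angle:*

*(i) $n^{N_t}v(f\circ F_t,\theta_t)$ is a martingale.*

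*(ii) $\langle K^{N_t}\rangle\le Ke^{-X(K+1)t}$.*

*(iii) $N_\tau\le N_t+1$, and $\langle e^{0.74(\tau-t)}\rangle\le C$ conditionally on the process up to time $t$.*

*(iv) For sufficiently small $x>0$, $\ \langle K^{N_t};\ \sup|F_t|>e^{-xt}\rangle\le Ce^{-0.23t}$.*

**Proposition.** *Suppose $A\le\mathrm{Re}X(k)+0.01$. Suppose that the roots $X_i$ of $g_X(2\pi)=n$ with real part at most $A$ are simple and satisfy $\mathrm{Re}X_i<A$. Then every blow-up limit has the form*

$$v(f,\theta)=\sum_i c_i\,r^{-X_i}g_{X_i}(\theta).$$

*In particular $v=0$ if there is no such root.*

*Proof.* Let $f_1'(0)=f_2'(0)$, and put $h=f_1^{-1}\circ f_2$ near $0$. By Lemma 2(i), (iii) and (P1), optional stopping gives

$$\Delta:=v(f_1,\theta)-v(f_2,\theta)=\langle n^{N_\tau}\Delta_\tau\rangle,\qquad \Delta_\tau=v(f_1\circ F_\tau,\theta_\tau)-v(f_2\circ F_\tau,\theta_\tau).$$

We show that $\Delta=0$ by letting $t\to\infty$. Constants may depend on $f_1,f_2$. By (4), $A-X(K+1)\le0.76$.

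*Step 1: $v$ depends on finitely many Taylor coefficients of $f$.* Fix $x\le0.01$ as in Lemma 2(iv). Since $|\Delta_\tau|\le Ce^{A\tau}$, parts (ii) and (iii) give a constant $c_0$, depending only on $k$ and $A$, such that $\tau>c_0t$ contributes $o(1)$. So assume $\tau\le c_0t$.

Choose $p$ with $(p+1)x>c_0+2$, and suppose that $f_1$ and $f_2$ agree to order $p$. Put $\eta=e^{-t}$ if $\sup|F_t|\le e^{-xt}$, and $\eta=e^{-(1-x)t/2}$ otherwise. In both cases $|F_\tau|\le e^{-xt}$ on $(1-\eta)\mathbb D$. In the second case this is the growth theorem, $|F_\tau(z)|\le e^{-\tau}/(1-|z|)^2$. Thus $h$ moves the points of $F_\tau((1-\eta)\mathbb D)$ by $O(e^{-(p+1)xt})=o(e^{-\tau}\eta^2)$.

By Koebe's theorems, for $|z|\le1-2\eta$ the image under $F_\tau$ of the disc of radius $\eta$ about $z$ contains the disc of radius $e^{-\tau}\eta^2/16$ about $F_\tau(z)$. Hence

$$\psi(z)=F_\tau^{-1}\circ h\circ F_\tau\big((1-2\eta)z\big)$$

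is a univalent self-map of $\mathbb D$ within $3\eta$ of the identity. It satisfies $f_1\circ F_\tau\circ\psi=f_2\circ F_\tau((1-2\eta)\,\cdot)$.

Two applications of (P3) give $|\Delta_\tau|\le C\eta^{0.95}e^{A\tau}$. By Lemma 2,

$$|\Delta|\le Ce^{[A-X(K+1)-0.95]t}+Ce^{[A-0.475(1-x)-0.23]t}+o(1)\to0.$$

*Step 2: $v$ depends on $f$ only through $f'(0)$.* Now assume only $h(z)=z+O(z^2)$. On $|z|\le\frac12$, Koebe's estimates give $F_\tau^{-1}\circ h\circ F_\tau(z)=z+O(e^{-\tau})$. So its Taylor polynomial $P$ of degree $p$ differs from $z$ by coefficients of size $O(e^{-\tau})$.

For a suitable $\varepsilon=Ce^{-\tau}$, the map $\psi(z)=P((1-\varepsilon)z)$ is a univalent self-map of $\mathbb D$ within $O(\varepsilon)$ of the identity. The maps $f_1\circ F_\tau\circ\psi$ and $f_2\circ F_\tau((1-\varepsilon)\,\cdot)$ agree to order $p$, so by Step 1 they give the same value of $v$.

Then (P3) yields $|\Delta_\tau|\le Ce^{(A-0.95)\tau}$, and $|\Delta|\le Ce^{[A-X(K+1)-0.95]t}\to0$.

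*Step 3: $v$ does not depend on $\arg f'(0)$.* We compare the two explorations, an idea due to Dubédat [16]. Write $v=G(t,\chi,\theta)$, where now $f'(0)=e^{t+i\chi}$. By (P4), $G$ is annihilated, as a distribution, by both generators

$$-\partial_t+3(\partial_\chi-\partial_\theta)^2+\cot\tfrac\theta2\,\partial_\theta,\qquad -\partial_t+3\partial_\theta^2-\cot\tfrac\theta2\,(\partial_\chi-\partial_\theta).$$

Their difference is $(3\partial_\chi-6\partial_\theta+\cot\frac\theta2)\,\partial_\chi$. So the $j$th Fourier coefficient of $G$ in $\chi$ equals $c_j(t)e^{ij\theta/2}\sin^{1/3}\frac\theta2$ for $j\ne0$. By (P3) it varies by only $O(\theta^{0.95})$ near $\theta=0$, which forces $c_j=0$. Therefore $G=G(t,\theta)$, and

$$\partial_tG=\mathcal LG,\qquad G(t,\theta)-G(t,0)=O(\theta^{0.95}),\qquad G(t,2\pi)=nG(t,0). \tag{6}$$

The equation and its condition at $0$ are those of the one-arm problem [6].

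*Step 4: solution of (6).* Define the Volterra operator

$$(\mathcal Vg)(\theta)=\frac13\int_0^\theta\sin^{-2/3}\tfrac{\theta'}2\int_0^{\theta'}\sin^{2/3}\tfrac{\theta''}2\;g(\theta'')\,d\theta''\,d\theta'.$$

It satisfies $\mathcal L\mathcal Vg=g$ and $\mathcal Vg=O(\theta^2)$. Its kernel is bounded, so $\|\mathcal V^j\|\le C^j/j!$. With $e_j=\mathcal V^j1$ we have $g_X=\sum_j(-X)^je_j$.

Let $q(t)=e^{-t^2}$. By (P1), the convolution $\tilde G=q*G$ in $t$ is entire in $t$. The nonconstant solutions of $\mathcal Lg=0$ vary like $\theta^{1/3}$ near $0$, so (6) gives $\tilde G=\tilde G(t,0)+\mathcal V\partial_t\tilde G$. Iterating, with Cauchy's estimates for the remainder,

$$\tilde G(t,\theta)=\sum_je_j(\theta)\,\partial_t^j\tilde G(t,0). \tag{7}$$

At $\theta=2\pi$ this says $\kappa*G(\cdot,0)=0$, where $\kappa=\sum_je_j(2\pi)q^{(j)}-nq$. The function $\kappa$ decays faster than any exponential, and

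$$\hat\kappa(X):=\int\kappa(t)e^{Xt}dt=(g_X(2\pi)-n)\,\hat q(X).$$

Put $Q(X)=\prod_i(X-X_i)$. The function $Q\hat q/(g_X(2\pi)-n)$ is holomorphic on a strip slightly wider than $-A'\le\mathrm{Re}X\le A$, and has Gaussian decay along it. It is therefore the transform of a function $\kappa_1$ that is integrable against $e^{At}+e^{-A't}$.

By (P1) we may convolve the equation with $\kappa_1$, which gives $Q(-\partial_t)\big(q*q*G(\cdot,0)\big)=0$. Convolution with $q$ is injective on exponentially bounded functions. Hence $G(t,0)=\sum_ic_ie^{-X_it}$, and (7) gives the claim. $\square$

## Proof of the theorem

Fix $\Lambda>0$. Call $t\in\Lambda\mathbb N$ a *record* if $m(t)$ equals the supremum of $r^A|u|$ over the window $e^{t-\Lambda}<r\le e^t$. That window rescales to a precompact set, so a blow-up limit taken along records is nonzero.

*Part (a).* Take $\Lambda=1$, a closed disc of fugacities, and $A<\mathrm{Re}X(k)$ throughout the disc. All blow-up limits vanish by the Proposition. So there are no records after some time that is common to the disc. Hence $m$ is uniformly bounded, and $|u|\le Cr^{-A}$.

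*Part (b).* Take $\Lambda=1$ and a small closed disc in $\Omega$. Choose $A$ so that, throughout the disc, $\mathrm{Re}X(k)<A\le\mathrm{Re}X(k)+0.01$ and all other roots have real part above $A$.

Every blow-up limit is then $c\,r^{-X}g_X(\theta)$. Along records $c\neq0$, so $m(t_j+1)/m(t_j)\to e^{A-\mathrm{Re}X}>1$. There is thus a $t_0$, common to the disc, such that any record $t\ge t_0$ has $m(t+1)>m(t)$. This makes $t+1$ a record. Each $k$ is consequently of one of two types:

1. There is no record after $t_0$. Then $m$ is bounded and $|W_k(L)|\le CL^{-A}$.
2. All large integers are records. Then no blow-up limit vanishes.

The condition $m(t+1)>m(t)$ is open in $k$. So the second type forms an open set, and on its compact subsets the records begin by a common time. Since $g_X(0)=1$, we obtain (3) there, locally uniformly and for arbitrary domains.

The points of the first type therefore make up the relatively closed set

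$$Z=\{k\in\Omega:\ \limsup_L p_L(k)<-\mathrm{Re}X(k)\},\qquad p_L(k)=\frac{\ln|W_k(L)|}{\ln L}.$$

To show that $Z$ is small we use potential theory, as is common in the study of partition-function zeros [18]. The $p_L$ are subharmonic on $\mathbb C$ and locally uniformly bounded above. By the Brelot–Cartan theorem [17], the upper regularization $p^*$ of $\limsup p_L$ is subharmonic, and it equals $\limsup p_L$ off a set $E$ of zero capacity.

Part (a) gives $p^*\le-\mathrm{Re}X$, and the identity $W_2=1$ of [1] gives equality at $k=2$. By the maximum principle, $p^*=-\mathrm{Re}X$ on $\Omega$. Taking averages over small discs extends this to $\mathbb C$. In particular $Z\subset E$, so $Z$ has zero length.

Every point of $\Omega$ is thus surrounded by a small circle that avoids $Z$. Near this circle (3) holds uniformly. By Rouché's theorem, the number $\nu$ of zeros of $W_k(L)$ inside it is eventually constant, and these zeros stay away from the circle.

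Let $P_L$ be the monic polynomial with these zeros. The harmonic functions $\ln|W_k(L)/P_L(k)|/\ln L$ tend to $-\mathrm{Re}X$ on the circle, hence also inside. So $P_L\to0$ at every point of $Z$ inside the circle. There can be at most $\nu$ such points, and $Z$ is discrete.

Finally, for $k>0$ we have $W_k\ge W_{k'}$ whenever $0<k'<k$. Letting $k'\uparrow k$ outside $Z$ shows that $k\notin Z$. For $k=0$, $W_0$ is the two-arm probability, so $0\notin Z$ by (I1).

*Part (c).* Let $k<-1$ with $k\notin E$, and take $A$ slightly above $\mathrm{Re}X$. Since $u$ is real, every blow-up limit is $\mathrm{Re}[c\,r^{-X}g_X(\theta)]$.

Choose $\Lambda=\pi/|\mathrm{Im}X|$. Replacing $r$ by $e^\Lambda r$ multiplies $r^A|v|$ by $e^{(A-\mathrm{Re}X)\Lambda}>1$, so the same two types arise. The first is excluded because $k\notin E$. Thus $|c|$ is bounded away from $0$ and $\infty$ over all blow-up limits.

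Let $e^t$ be the conformal radius of the hexagonal domain of size $L$. We can then choose such constants $c_L$ for which the function rescaled at $t$ is $\mathrm{Re}[c_Lr^{-X}g_X]+o(1)$, locally uniformly. Put $C_L=c_Lm(t)e^{-At}$. Evaluating at the hexagonal domain gives the first claim. Comparing the approximations for $L$ and $L'$ gives the second, because the function $\mathrm{Re}[c\,r^{-X}]$ determines $c$.

*Part (d).* The bound on the number of zeros was obtained in (b). The $p_L$ converge almost everywhere, so by compactness of subharmonic functions [17] they converge to $-\mathrm{Re}X$ in $L^1_{\rm loc}(\mathbb C)$. Apply $\frac1{2\pi}\nabla^2$. The limiting measure vanishes on $\Omega$. Its mass on $[k,-1]$ is $\frac1{2\pi}$ times the jump of $\mathrm{Im}X$ across the half-line at $k$, and by (2) this jump is $3y$. $\square$

## Discussion

We have proven the nested-path exponent on the lattice in a regime governed by cancellations. Through the identity $W_k=\langle(k-1)^N\rangle$, the theorem also proves the nested-loop exponent of [3] for negative and complex loop weights, with the same exceptions.

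The uniformity in $k$ gives information on individual probabilities. Near $k=0$, the holomorphic functions $\ln(W_k/W_0)/\ln L$ converge to $X(0)-X(k)$. Setting $k=z/\ln L$ and using $X'(0)=-1/(\sqrt3\pi)$, we find, for each fixed $j$,

$$\mathbb P(\mathcal R=1,\ \ell=j)\sim W_0(L)\,\frac1{j!}\Big(\frac{\ln L}{\sqrt3\,\pi}\Big)^j ,$$

in agreement with the prediction of [2].

Some questions remain open. We have not shown that $Z$ is empty, although it has only finitely many points in each interval $[-1+\varepsilon,0)$. At $k=-1$ we obtain only the upper bound $L^{-2/3+o(1)}$. The method gives no rate, so it does not show that $L^XW_k(L)$ converges. Bond percolation on the square lattice is not treated.

---

# Supplementary material

## Proof of Lemma 1

Let $s$ be a state with large radius $r$, and put $\rho=r/20$.

### Large loops

Let $H$ count the loops around the center of diameter at least $\rho/2$. We claim that, uniformly in $s$,

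$$\langle b^H\rangle\le C_b\qquad\text{for every }b\ge1. \tag{S1}$$

With at most one exception, each such loop is the outer boundary of its own cluster. That cluster has diameter at least $\rho/2-2$. It comes within unit distance of the segment from $0$ to the nearest boundary point, which has length at most $r$.

Cut this segment into $p$ equal pieces. By RSW, a given piece is joined to distance $\rho/5$ with probability at most $Cp^{-c}$. By BK, the probability of $j$ such black clusters is at most $(j+1)^p(Cp^{-c})^j$. The same holds for white clusters. Since $p$ is arbitrary, (S1) follows.

### Reduction to two arcs

Let $B$ consist of the hexagons centered within distance $\rho$ of $0$. Call its outer neighbors the *ring*. Reveal all hexagons outside $B$.

At each stage, the *current domain* is the component of the center among the unrevealed hexagons. Its boundary is colored by the adjacent revealed hexagons. While this boundary has at least four color changes, look at the hexagons of the current domain at which the changes occur, and reveal the one farthest from the center. Stop when at most two changes remain, or when the farthest such hexagon is the central one. Call the final domain $D'$. It depends only on $B$ and the ring.

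A newly revealed hexagon is adjacent to revealed hexagons of both colors. By induction, every revealed hexagon of $B$ is joined to the ring by a revealed path of its own color.

Suppose the procedure selects a hexagon at distance $x$ from the center. All color changes, of which there are at least four, then lie within distance $x+1$. By planarity, the paths just described contain four alternating arms from distance $x+2$ to the ring.

Let $J$ be the smallest depth of a hexagon adjacent to $D'$. It is the number of loops that surround $D'$ without meeting it, so $J\le H$. We define a state $s'$ in two cases.

* If at most two changes remain, $s'$ is $D'$ with the boundary of depth $J$ declared white and that of depth $J+1$ declared black, exchanging the colors if necessary.
* Otherwise every loop that enters $D'$ or surrounds the center within $D'$ touches the center, so $N=J$. We let $s'$ be the single hexagon with white boundary.

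In both cases $N(s)=J+N(s')$. The pair $(J,s')$ is determined by the hexagons outside $D'$, and those inside remain unbiased. Using (I1) for the four arms,

$$u(s)=\langle n^Ju(s')\rangle,\qquad r(s')\le r/e,\qquad \mathbb P(r(s')\le x)\le C(x/\rho)^{6/5}. \tag{S2}$$

Since $1.05A<6/5$, the $L^{1.05}$ norm of $r(s')^{-A}$ is at most $Cr^{-A}$. Hölder's inequality and (S1) give $|u(s)|\le Cm(\ln r-1)\,r^{-A}$. This proves (i).

### Moving the boundary

Let $\tilde s$ be $\varepsilon$-inside $s$. Use the same coloring and the same $\rho$ for both, so that they produce the same $D'$. From now on, distances refer to the coordinate $f^{-1}$. There all hexagons have diameter $o(1)$ by Beurling's estimate, and the ring lies in $\frac1{10}\mathbb D$.

We construct an event $\mathcal B$, determined by the hexagons within distance $\frac12$ of $\partial\mathbb D$, outside which every ring hexagon has the same depth in $s$ and $\tilde s$. Outside $\mathcal B$ the pairs $(J,s')$ then agree. Moreover, $\mathcal B$ is independent of $r(s')$. So (S1), (S2) and Hölder's inequality give

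$$|u(s)-u(\tilde s)|\le C\,\mathbb P(\mathcal B)^{1/1.05}\,m(\ln r)\,r^{-A}. \tag{S3}$$

The event $\mathcal B$ will consist of arms near the boundary, as in the continuity arguments of [15].

Fix a ring hexagon $z$. Let $\mathcal C$ be the outermost cluster of $s$ that contains $z$ or a circuit around $z$. It touches the boundary. Its depth is $1$ if it is black, $0$ if it is white and touches the white arc, and $2$ otherwise. Define $\tilde{\mathcal C}$ in the same way for $\tilde s$.

If $\tilde{\mathcal C}\subset\mathcal C$, the loops around $z$ that do not surround these clusters are the same in both states. The depths of $z$ can therefore differ in only two cases.

*Case 1: $\tilde{\mathcal C}\not\subset\mathcal C$.* Then $\tilde{\mathcal C}$ is surrounded in $D$ by a circuit of the opposite color. Since $\tilde{\mathcal C}$ comes within $\varepsilon$ of some $\zeta\in\partial\mathbb D$, the circuit passes between $\tilde{\mathcal C}$ and $\zeta$. The circuit supplies two disjoint arms from distance $3\varepsilon$ to distance $\frac13$ around $\zeta$, and $\tilde{\mathcal C}$ supplies a third.

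*Case 2: $\tilde{\mathcal C}\subset\mathcal C$, both are white, and exactly one touches its white arc.* Suppose first that $\theta\le2\pi-\eta$, with $\varepsilon\ll\eta$. Below, $c>0$ is a small constant depending on $\eta$.

Choose a hexagon $z_0$ of $\tilde{\mathcal C}$ on the segment from $z$ to the midpoint of $I'$. It lies at distance at least $c$ from $I$. In one state, a simple white path $P$ joins $z_0$ to the white arc. In the other, a simple black path $\Gamma$ with both ends on the black arc separates $z_0$ from the white arc.

Prolong the ends of $\Gamma$ to $I$, and the end of $P$ to $I'$, by segments of length at most $\varepsilon$. The $\varepsilon$-neighborhood of $I$ is simply connected and avoids $z_0$. So the prolonged $\Gamma$, closed up along $I$, winds around $z_0$. Hence $\Gamma$ has diameter at least $c$, and the two prolonged paths meet. Since $\Gamma$ and $P$ are disjoint, they meet on an added segment. Let $\zeta\in\partial\mathbb D$ be the endpoint of that segment. Both paths come within $2\varepsilon$ of $\zeta$.

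* If the segment belongs to $P$, then $\zeta\in I'$. The two halves of $\Gamma$ run from near $\zeta$ to near $I$, and $\mathcal C$ supplies a white arm.
* If it belongs to $\Gamma$, then $\zeta\in I$. The two halves of $P$ run from near $\zeta$ to $z_0$ and to near $I'$, and $\Gamma$ supplies a black arm.

Decrease $c$ if necessary, and let $d$ be the distance from $\zeta$ to $\{1,e^{i\theta}\}$, capped at $c$. Either way there are three disjoint arms from distance $3\varepsilon$ to $d-3\varepsilon$, and two from $3\varepsilon$ to $c$. This description also covers Case 1.

Let $\mathcal B$ be the event that such arms exist for some $\zeta$, and take a union bound over an $\varepsilon$-net of $\partial\mathbb D$. By (I3) and independence in disjoint annuli, a point with $d\approx j\varepsilon$ contributes at most $C_\eta\,j^{-2}\cdot j\varepsilon+o(1)$. Therefore

$$\mathbb P(\mathcal B)\le C_\eta\,\varepsilon\ln(1/\varepsilon)+o(1).$$

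With $\eta=\pi/2$, (S3) gives $\delta=C\varepsilon^{0.95}$.

If instead $\theta>2\pi-\eta$, Case 2 requires a white arm from distance $\eta+\varepsilon$ to distance $\frac13$ around the point $1$. We let $\mathcal B$ consist of this event and the arms of Case 1. By (I3), its probability is at most $C(\eta+\varepsilon)^{1/3}+C\varepsilon+o(1)$. Since $\eta$ is arbitrary, $\delta(\varepsilon)\to0$ uniformly in $\theta$. This proves (ii). $\square$

## Proof of Lemma 2

*(i)* Let $\theta^\varepsilon$ solve the same equation as $\theta$, but jump to $\varepsilon$ whenever it hits $0$. The drift is decreasing in the angle, so $\theta\le\theta^\varepsilon\le\theta+\varepsilon$ until $\theta^\varepsilon$ reaches $2\pi$.

Between jumps, $v(f\circ F_t,\theta_t^\varepsilon)$ is a martingale by (P4). On a bounded time interval, each jump changes it by $O(\varepsilon^{0.95})$ by (P3). The scale function $\int\sin^{-2/3}(\theta/2)\,d\theta$ shows that the expected number of jumps before $2\pi$ is reached is $O(\varepsilon^{-1/3})$. The total error thus vanishes as $\varepsilon\to0$.

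By continuity of $v$, the process $v(f\circ F_t,\theta_t)$ is a martingale up to the first restart. Property (P2) carries this across restarts, and (ii) supplies the integrability.

*(ii)* Put $X=X(K+1)\le0$. The series in (5) then has nonnegative coefficients, so $1\le g_X\le K$. The process $K^{N_t}e^{Xt}g_X(\theta_t)$ is a nonnegative local martingale, and the bound follows.

*(iii)* A restart puts the angle at $0$, so at most one occurs in $(t,\tau]$. Let $3\beta^2=0.74$, so that $0<\beta<\frac12$. On $[\pi,2\pi]$ the function $g=\cos\beta(2\pi-\theta)$ is positive and increasing, and the drift is nonpositive. Hence $\mathcal Lg\le-0.74\,g$, which gives the exponential moment.

*(iv)* Angles driven by the same $U$ interlace, so changing the starting angle changes $N_t$ by at most one. We may therefore start from $0$. Put $\varrho=e^{-xt}$, and let $H_\varrho$ count all restart times at which the map $F$ has supremum above $\varrho$.

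By (I4) and (S1), $H_{1/2}$ has all exponential moments. Wait for a restart at which the supremum is at most $\frac12$, uniformize, and repeat. By the Schwarz lemma, $H_\varrho$ is dominated by a sum of $\lceil\log_2(1/\varrho)\rceil$ independent copies of $H_{1/2}+1$. Thus

$$\langle b^{H_\varrho}\rangle\le C_b\,\varrho^{-C_b}\qquad\text{for every }b\ge1. \tag{S4}$$

Let $\bar\theta$ and $\bar H_\varrho$ be the mirror objects, driven by $-U$. Comparison of solutions gives $\theta+\bar\theta\le2\pi$. So when either angle restarts, the other is at $0$. The merged restart times $S_1<S_2<\cdots$ therefore have independent, identically distributed increments. By symmetry, each is assigned to $\theta$ or $\bar\theta$ by an independent fair coin.

The first restart $T$ of $\theta$ is thus a geometric sum of these increments. Optional stopping with (5) gives $\langle e^{XT}\rangle=1/(2\cos\pi\phi)$ for $X\le0$, and so

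$$\langle e^{XS_1}\rangle=\frac2{1+2\cos\pi\phi}.$$

The right side is analytic along the real interval $X<\frac14$. The Laplace transform of a positive measure is singular at its abscissa of convergence. Hence $\langle e^{0.24S_1}\rangle<\infty$.

Put $H'=H_\varrho+\bar H_\varrho$. If $\sup|F_t|>\varrho$, then $N_t\le H'$ and $t<S_{H'+1}$. For any $\gamma>0$, splitting according to whether $H'\le\gamma t$ gives

$$\langle K^{N_t};\ \sup|F_t|>\varrho\rangle\le K^{\gamma t}\langle e^{0.24S_1}\rangle^{\gamma t+1}e^{-0.24t}+e^{-t}\big\langle(Ke^{1/\gamma})^{H'}\big\rangle .$$

Choose $\gamma$ so small that the first term is at most $Ce^{-0.23t}$. By (S4) and the Cauchy–Schwarz inequality, the second term is at most $Ce^{-t}e^{Cxt}$. This is at most $Ce^{-t/2}$ when $x$ is small enough. $\square$
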